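\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.54cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\sE}{\mathsf E}
\newcommand{\sg}{\mathsf g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
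\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\renewcommand{\d}{\mathrm d}

\begin{document}

\title{Gradient models with non-convex potentials in bounded domains:\\ Gaussian free field, SLE$_4$ and the maximum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider gradient interface models in bounded domains, for the non-convex potentials that Buchholz, Cotar and Schweiger recently treated in infinite volume: $V$ is even, $V'(s)\ge\alpha s$ for $s\ge0$, and $V''$ is bounded. Assuming that all phases with zero tilt have the same stiffness, we prove that the field converges to the Dirichlet Gaussian free field in every dimension $d\ge2$. In two dimensions we also prove that the cluster of the boundary has a conformally invariant limit, that its outer boundary converges to SLE$_4$ in the Carath\'eodory sense, and that the maximum has the same leading order as for the free field.

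For potentials of Ginibre type, the convergence of the field and of the boundary cluster needs no assumption on the phases, and holds also when several phases coexist. For an explicit non-convex class, all the results hold at all but countably many temperatures. The main tool is an asymptotically exact form of the Brascamp--Lieb inequality which is uniform in the domain.
\end{abstract}

\tableofcontents

\section{Introduction}

A gradient interface model assigns a real height to each site of a finite set $\Lambda\subset\Z^d$, according to the law
\begin{equation}\label{e:model}
\nu_\Lambda^\psi(\d\phi)=\frac1{Z_\Lambda^\psi}\prod_{b\cap\Lambda\ne\emptyset}w(\nabla\phi(b))\prod_{x\in\Lambda}\d\phi(x),\qquad w=\e^{-\beta V}.
\end{equation}
The first product runs over nearest-neighbour bonds, and $\phi=\psi$ outside $\Lambda$. We omit $\psi$ when it is zero. The universality conjecture predicts that if $\Lambda$ is a fine discretisation of a domain $D$, then $\phi$ looks like a multiple of the Gaussian free field (GFF) in $D$. In two dimensions the prediction extends to features that are not continuous functions of the field as a distribution, such as level lines and extreme values.

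For uniformly convex $V$ much of this is known. Buchholz, Cotar and Schweiger \cite{BCS} recently made a large step beyond convexity. They consider potentials such that
\begin{equation}\label{e:A}
V\in C^2(\R)\text{ is even},\qquad V'(s)\ge\alpha s\text{ for }s\ge0,\qquad \sup|V''|<\infty,
\end{equation}
for some $\alpha>0$. \emph{We assume \eqref{e:A} throughout.} They write $w$ as a mixture of strongly log-concave weights, and deduce that every ergodic infinite volume measure with zero tilt scales to a GFF. The finite volume problem is left open in \cite[Section 1.3]{BCS}. The obstacle is that the mixing variables then form a strongly correlated environment which is not stationary.

In this paper we show that it suffices to know the local statistics of that environment. The resulting estimate is uniform in the domain and in the test function. This lets us apply it in random fractal domains and on many scales at once, and so it gives access to the geometry of the surface.

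\subsection{The scaling limit in finite volume}

By a \emph{phase} we mean a shift-invariant ergodic gradient Gibbs measure $\mu$ with zero tilt whose gradients have finite second moments. By \cite[Theorem 1.5]{BCS}, each phase scales to the GFF associated with an operator $-\nabla\cdot q(\mu)\nabla$. We call the matrix $q(\mu)$ its \emph{stiffness}. There may be several phases, with different scaling limits \cite{BK,BS}. A theorem in finite volume must therefore either exclude this or identify the phase that is selected by the boundary.

\begin{definition}
We say that (U) holds if all phases have the same stiffness. We say that (G) holds, or that $w$ is of \emph{Ginibre type}, if $(s,t)\mapsto w(s+t)w(s-t)$ is a positive semidefinite kernel.
\end{definition}

Under (U) the common stiffness commutes with the symmetries of the lattice, so it equals $q\,\mathrm{Id}$ for some $q>0$. Under (G) the measures $\nu_\Lambda$ converge to a single symmetric phase (Lemma \ref{l:ginibre}), and we write $q\,\mathrm{Id}$ for its stiffness.

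Condition (U) holds whenever there is only one phase. This is the case for uniformly convex potentials \cite{FS}, in the high temperature regime of \cite{CD}, and for the model of \cite{BK} at all but countably many values of its mixing parameter \cite{Buc}. The next proposition gives further examples.

\begin{proposition}\label{p:examples}
\begin{itemize}
\item[(a)] If $w$ is a finite mixture of centred Gaussian weights, then (G) holds.
\item[(b)] Suppose that $V$ satisfies \eqref{e:A} and that, up to an additive constant,
\begin{equation}\label{e:cos}
V(s)=\frac\theta2s^2+\int(1-\cos ks)\,\pi(\d k)
\end{equation}
with $\theta>0$ and a finite positive measure $\pi$. Then (G) holds for every $\beta>0$, and (U) holds for all but countably many $\beta>0$.
\end{itemize}
\end{proposition}

Part (a) includes the model of \cite{BK} at its point of phase coexistence. Part (b) includes the non-convex potential $V(s)=s^2/8-\cos s$ of \cite[Example 1.1]{BCS}.

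\begin{definition}\label{d:approx}
Sets $\Lambda_\eps\subset\Z^d$ \emph{approximate} a bounded open set $D\subset\R^d$ if the following two conditions hold.
\begin{itemize}
\item[(D1)] The sets $\eps\Lambda_\eps$ are uniformly bounded. For every compact $D'\subset D$ we have $D'\cap\eps\Z^d\subset\eps\Lambda_\eps$ for small $\eps$.
\item[(D2)] If functions on $\eps\Z^d$ vanish outside $\eps\Lambda_\eps$, then every weak $H^1(\R^d)$ limit point of their multilinear interpolations belongs to $H^1_0(D)$.
\end{itemize}
\end{definition}

For example, $\Lambda_\eps=\eps^{-1}D\cap\Z^d$ approximates $D$ if $D$ is a Lipschitz domain. Let $G_D$ be the inverse of $-\Delta$ on $H_0^1(D)$, and set
\[
\Phi_\eps(f)=\eps^{1+d/2}\sum_{x\in\Lambda_\eps}f(\eps x)\phi(x).
\]

\begin{theorem}\label{t:gff}
Let $d\ge2$ and assume (U) or (G). If $\Lambda_\eps$ approximates $D$, then for every $f\in C_c^\infty(\R^d)$
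\[
\lim_{\eps\to0}\nu_{\Lambda_\eps}\big(\e^{\Phi_\eps(f)}\big)=\exp\Big(\frac1{2q}(f,G_Df)\Big).
\]
In particular, $\Phi_\eps$ converges in law to the zero-boundary GFF in $D$ with covariance $G_D/q$.
\end{theorem}

\subsection{Conformal invariance and extremes in two dimensions}

\subsubsection*{The results}

Let $D\subset\R^2$ be a Jordan domain with Lipschitz boundary. Let $D_\eps$ be the interior of a simple cycle in $\eps\Z^2$, and suppose that these cycles converge to $\partial D$ uniformly, after suitable parametrisation. Let $\eps\Lambda_\eps=D_\eps\cap\eps\Z^2$. We fix $h>0$ and consider two kinds of boundary data.
\begin{itemize}
\item \emph{Constant data:} $\psi=h$ on the whole cycle.
\item \emph{Two-arc data:} $\partial D$ is split at two points into a closed arc $L$ and an open arc $R$. We take $\psi=h$ on an arc $L_\eps$ of the cycle that converges to $L$, and $\psi=0$ on the remaining arc $R_\eps$.
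\end{itemize}

Given $\phi$, declare each bond $\{x,y\}$ that meets $\Lambda_\eps$ \emph{open}, independently, with probability
\begin{equation}\label{e:open}
\Big(1-\frac{w(\phi(x)+\phi(y))}{w(\phi(x)-\phi(y))}\Big)_+.
\end{equation}
This is positive exactly when $\phi(x)$ and $\phi(y)$ have the same sign. The open clusters are the Fortuin--Kasteleyn clusters of the sign of $\phi$, as in \cite{She,CAP}. For quadratic $V$ they are the sign clusters of the GFF on the cable system \cite{Lup}. Let $\cA_\eps\subset\overline{D_\eps}$ be the union of $\partial D_\eps$ and all open paths that start from it.

The limit of $\cA_\eps$ will be a first passage set of Aru, Lupu and Sep\'ulveda. We use the following characterisation.

\begin{theorem}[{\cite[Definition 4.1 and Theorem 4.3]{ALS1}}]\label{t:ALS}
Let $\Phi$ be a GFF in a Jordan domain $D$ with covariance $G_D/q$ and non-negative piecewise constant boundary values. There is a connected compact set $\partial D\subset\A\subset\overline D$, which is a measurable function of $\Phi$, with the following property. In $D$ we have $\Phi=\fm+\Phi'$, where $\fm$ is a non-negative measure carried by $\A$, and given $(\A,\fm)$ the field $\Phi'$ is a zero-boundary GFF with covariance $G_{D\setminus\A}/q$. Any connected compact set between $\partial D$ and $\overline D$ that is coupled with $\Phi$ and has this property equals $\A$ almost surely.
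\end{theorem}

The law of $\A$ is conformally invariant. For two-arc data, let $O_\eps$ be the component of $D_\eps\setminus\cA_\eps$ that is adjacent to $R_\eps$. The part of $\partial O_\eps$ that does not belong to $R_\eps$ is the \emph{interface}. Domains $O_\eps$ converge to $O$ in the \emph{Carath\'eodory sense} if every compact subset of $O$ lies in $O_\eps$ for small $\eps$, and every point of $\partial O$ is a limit of points of $\partial O_\eps$.

\begin{theorem}\label{t:sle}
\begin{itemize}
\item[(a)] Consider constant data and assume (U) or (G), or consider two-arc data and assume (U). Let $\Phi$ be the GFF with covariance $G_D/q$ and the corresponding boundary values. Then $(\Phi_\eps,\cA_\eps)$ converges in law to $(\Phi,\A)$, in the product of the topology of distributions on $D$ and the Hausdorff topology.
\item[(b)] Consider two-arc data with $h=\sqrt{\pi/(2q)}$ and assume (U). Then the interface converges to chordal SLE$_4$. More precisely, $O_\eps$ converges in law, in the Carath\'eodory sense, to the domain between $R$ and a chordal SLE$_4$ curve in $D$ that joins the endpoints of $L$.
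\end{itemize}
\end{theorem}

\begin{theorem}\label{t:max}
Consider zero boundary data, and let $\sg=1/(2\pi q)$.
\begin{itemize}
\item[(a)] Assume (U) or (G). If $\eps x_\eps\to z\in D$, then $\phi(x_\eps)/\sqrt{\log(1/\eps)}$ converges in law to $\mathcal N(0,\sg)$.
\item[(b)] Assume (U). Then $\max_{\Lambda_\eps}\phi/\log(1/\eps)\to2\sqrt{\sg}$ in probability.
\end{itemize}
\end{theorem}

By Proposition \ref{p:examples}, for a potential of the form \eqref{e:cos} all parts of Theorems \ref{t:gff}, \ref{t:sle} and \ref{t:max} hold at all but countably many temperatures.

\subsubsection*{State of the art}

For uniformly convex potentials, the infinite volume scaling limit is due to Naddaf and Spencer \cite{NS} and to Giacomin, Olla and Spohn \cite{GOS}. Miller treated bounded planar domains \cite{Mil1} and proved that the zero contour converges to SLE$_4$ \cite{Mil2}, extending the Gaussian result of Schramm and Sheffield \cite{SS1}. The leading order of the maximum was found by Bolthausen, Deuschel and Giacomin in the Gaussian case \cite{BDG} and by Belius and Wu in the uniformly convex case \cite{BW}; tightness is proved in \cite{SWZ}. These works on non-Gaussian fields in planar domains rest on a quantitative coupling from \cite{Mil1}, which is not available under \eqref{e:A}.

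Theorem \ref{t:sle} for quadratic $V$ is contained in \cite{ALS2}. Convergence to the GFF and to SLE$_4$ for uniform real Lipschitz functions on the triangular lattice, a convex model with a hard constraint, is the subject of the recent preprint \cite{OAI}. Gaussian fields in a prescribed stationary environment are studied in \cite{ASS,SZ}.

For non-convex potentials, the scaling limits in \cite{BS,CD,BCS} are in infinite volume, and the low temperature result of \cite{Hil} is on the torus. We do not know of earlier results on SLE$_4$ or on the sharp order of the planar maximum for non-convex potentials.

\subsubsection*{Outline of the proofs}

We condition on the mixing variables $\kappa$ of \cite{BCS}, which makes the model uniformly convex. The central estimate, Proposition \ref{p:mgf}, says that
\begin{equation}\label{e:informal}
\log\E\big(\e^{q(\nabla g,\nabla\phi)}\mid\kappa\big)=(1+o(1))\frac q2\|\nabla g\|^2
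\end{equation}
whenever $\nabla g$ is small and varies slowly. The domain does not enter, and $\|\nabla g\|$ may be large.

To prove \eqref{e:informal}, we couple the Langevin dynamics of the field with that of the exponentially tilted field, as Funaki and Spohn do in \cite{FS}. The difference solves a linear parabolic equation. In Section \ref{s:hom} we bound the homogenisation error for this equation by a weighted spatial average of a bounded \emph{local} function of its coefficients. So we only need to know the environment as seen from a random point. In Section \ref{s:ext} we show that in the limit this is a mixture of phases, by an entropy argument in the spirit of \cite{GPV}. The argument survives conditioning on events of probability $\e^{-L\|\nabla g\|^2}$.

Theorem \ref{t:gff} follows in Section \ref{s:gff}. In Section \ref{s:sle} we observe that, given the boundary cluster, the remaining field is a model of the same kind with a symmetric boundary interaction. By the uniformity of \eqref{e:informal} it converges to the GFF in the random complement of the cluster. Theorem \ref{t:ALS} then identifies the limit, as in \cite{ALS2}. In Section \ref{s:max} we use \eqref{e:informal} with $\|\nabla g\|^2$ of order $\log(1/\eps)$ in a second moment argument.

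\subsection{Limitations and possible extensions}

We do not treat potentials for which both (U) and (G) fail. Phases of different stiffness could then share the domain, and we do not know whether zero boundary data prevent this. Our interface is the boundary of a cluster for \eqref{e:open}, which is a different curve from the zero contour of \cite{SS1,Mil2}. Carath\'eodory convergence does not see thin fjords of the interface, and uniform convergence of curves would need further crossing estimates. Non-zero tilt is outside the scope of the method, because we use that the conditional law given $\kappa$ is even.

\section{Extended measures in finite volume}\label{s:ext}

\subsection{Notation and pinned models}

Let $\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)$. We identify functions on bonds with $\R^d$-valued functions on sites. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $\ell^2$ inner product and norm, and $\nabla^*$ for the adjoint of $\nabla$. When $\Lambda$ is given, norms of gradients are taken over the bonds that meet $\Lambda$, and $G_\Lambda$ is the inverse of $\nabla^*\nabla$ with zero boundary values. Shifts are denoted by $\tau_x$.

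By \cite[Theorem 1.3]{BCS}, there are a countable set $K$, even functions $V_\kappa\in C^2(\R)$ and constants $0<c_0\le C_0$ such that
\begin{equation}\label{e:decomp}
w=\sum_{\kappa\in K}\e^{-V_\kappa},\qquad c_0\le V_\kappa''\le C_0.
\end{equation}
The \emph{extension} $\tilde\mu$ of a gradient measure $\mu$ is obtained by sampling, given the gradients $\eta$, independent variables $\kappa_b$ with probabilities $\e^{-V_{\kappa_b}(\eta(b))}/w(\eta(b))$.

An \emph{environment} is a triple $\omega=(\Lambda,r,\kappa)$. Here $\Lambda$ is finite, $\kappa_b\in K$ for each bond that meets $\Lambda$, and $r_b\ge0$ for each bond with exactly one endpoint $x_b$ in $\Lambda$. For $\phi$ vanishing outside $\Lambda$, let
\[
H_\omega(\phi)=\sum_{b\subset\Lambda}V_{\kappa_b}(\nabla\phi(b))+\sum_{|b\cap\Lambda|=1}V_{\kappa_b}(r_b+|\phi(x_b)|),\qquad \nu_\omega(\d\phi)=\frac{\e^{-H_\omega(\phi)}}{Z_\omega}\d\phi.
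\]
The function $H_\omega$ is even, and $H_\omega-\frac{c_0}2\|\nabla\phi\|^2$ is convex. The standard inequalities for strongly log-concave measures \cite{BL,Led} therefore give
\begin{equation}\label{e:BL}
\nu_\omega\big((f,\phi)^2\big)\le\frac{(f,G_\Lambda f)}{c_0},\qquad\nu_\omega\big(\e^{(f,\phi)}\big)\le\exp\Big(\frac{(f,G_\Lambda f)}{2c_0}\Big),
\end{equation}
and, if $|F(\phi)-F(\phi')|\le M\|\nabla(\phi-\phi')\|$,
\begin{equation}\label{e:conc}
\nu_\omega\big(|F-\nu_\omega(F)|\ge t\big)\le2\e^{-c_0t^2/(2M^2)}.
\end{equation}
Note that $(f,G_\Lambda f)\le\|F\|^2$ if $f=\nabla^*F$.

We call a law $\P$ of $\omega$ \emph{natural} if, given $(\Lambda,r)$, the probability of $\kappa$ is proportional to $Z_\omega$. If then $\phi$ is sampled from $\nu_\omega$, its law given $(\Lambda,r)$ is
\begin{equation}\label{e:pinned}
\nu_{\Lambda,r}(\d\phi)\propto\prod_{b\subset\Lambda}w(\nabla\phi(b))\prod_{|b\cap\Lambda|=1}w(r_b+|\phi(x_b)|)\,\d\phi.
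\end{equation}
For $r=0$ this is $\nu_\Lambda$. The case $r\ne0$ will arise from exploring a cluster.

When $r=0$ we also allow boundary data $\psi$, and write $\nu_\omega^\psi$ and $Z_\omega^\psi$. The bounds \eqref{e:BL} then hold for the centred field. For any extension $\tilde\psi$ of $\psi$ to $\Lambda$ we have
\begin{equation}\label{e:Z}
\e^{-C_0\|\nabla\tilde\psi\|^2/2}\le Z_\omega^\psi/Z_\omega\le1.
\end{equation}
For the lower bound, shift $\phi$ by $\tilde\psi$ and use Jensen's inequality and evenness. The upper bound holds because $t\mapsto Z_\omega^{t\psi}$ is even, and log-concave by Pr\'ekopa's theorem.

\subsection{Local limits}

\begin{definition}\label{d:regular}
Let $\omega_n$ be random environments, and let $g_n\ne0$ be deterministic finitely supported functions on $\Z^d$. The sequence $(\omega_n,g_n)$ is \emph{regular} if
\[
\|\nabla g_n\|_\infty\to0,\qquad\frac{\|\nabla^2g_n\|}{\|\nabla g_n\|}\to0,\qquad\dist(\supp g_n,\Lambda_n^c)\ge R_n
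\]
for deterministic $R_n\to\infty$. Let $p_n(x)=|\nabla g_n(x)|^2/\|\nabla g_n\|^2$. Sample $\omega_n$, then $\phi$ from $\nu_{\omega_n}$, and an independent site $x$ from $p_n$. A \emph{local limit} is a weak limit point of the laws of $\tau_x(\kappa,\nabla\phi)$. A regular sequence is \emph{$q$-homogeneous} if these laws are tight and every local limit is a mixture of extensions of phases with stiffness $q\,\mathrm{Id}$.
\end{definition}

\begin{lemma}\label{l:local}
Let $(\omega_n,g_n)$ be regular, and let $\Q_n$ be the law of $\omega_n$. Suppose that there are natural laws $\P_n$ whose relative entropies satisfy
\[
\mathcal H(\Q_n\mid\P_n)\,\|p_n\|_\infty\to0.
\]
Then the laws in Definition \ref{d:regular} are tight, and every local limit is a mixture of extensions of phases. In particular, under (U) the sequence is $q$-homogeneous.
\end{lemma}

\begin{proof}
We may assume that the distance condition of Definition \ref{d:regular} also holds under $\P_n$, since conditioning $\P_n$ on it preserves naturality and decreases the entropy.

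Fix a finite set $A$ and a bounded local function $F$ of $(\kappa,\nabla\phi)$. Let $\gamma_AF$ be its conditional expectation, under a natural law, given the heights outside $A$ and the $\kappa_b$ on bonds that do not meet $A$. Away from the boundary this is a fixed local function of $(\kappa,\nabla\phi)$, and it is continuous if $F$ is. Put $F_0=F-\gamma_AF$.

Split $\Z^d$ into residue classes modulo a large integer. Under $\P_n$, the translates of $F_0$ within one class are conditionally independent and centred, given the variables outside the corresponding translates of $A$. Hoeffding's lemma and H\"older's inequality give
\[
\log\E_{\P_n}\exp\Big(t\sum_xp_n(x)\tau_xF_0\Big)\le Ct^2\|p_n\|_\infty.
\]
The entropy inequality, optimised over $t$, now yields
\begin{equation}\label{e:DLR}
\Big|\E_{\Q_n}\sum_xp_n(x)\tau_xF_0\Big|\le C\big(\mathcal H(\Q_n\mid\P_n)\|p_n\|_\infty\big)^{1/2}\to0.
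\end{equation}

By \eqref{e:BL}, the gradients have second moments at most $1/c_0$, so they are tight. Take $F=\mathbf 1\{\kappa_b\notin K_0\}$, with $K_0$ finite and $b$ meeting $A$. Then $\gamma_AF$ is a continuous function of finitely many gradients, and it decreases to zero as $K_0\uparrow K$. So \eqref{e:DLR} and Dini's theorem show that $\kappa_b$ is tight as well.

For continuous $F$, \eqref{e:DLR} shows that every local limit is invariant under the kernels $\gamma_A$. It is thus the extension of a gradient Gibbs measure. It is shift-invariant, because
\[
\sum_x|p_n(x+e_i)-p_n(x)|\le2\|\nabla^2g_n\|/\|\nabla g_n\|\to0.
\]
By \eqref{e:BL}, the average of $\nabla_i\phi$ over a cube $B$ has second moment at most $1/(c_0|B|)$. Hence almost every ergodic component has zero tilt and finite second moments. Ergodic components of Gibbs measures are Gibbs \cite[Chapter 14]{Geo}, so they are phases.
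\end{proof}

\subsection{Potentials of Ginibre type}

The arguments of this subsection adapt the method of duplicate variables from \cite{Gin,MMP}.

\begin{lemma}\label{l:ginibre}
Assume (G). As $\Lambda\uparrow\Z^d$, the law of $\nabla\phi$ under $\nu_\Lambda$ converges to a phase $\mu^+$, which is invariant under all symmetries of the lattice. In particular, a regular sequence with natural laws and $r=0$ is $q$-homogeneous.
\end{lemma}

\begin{proof}
Multiply $\nu_\Lambda$ by $\e^{-m\phi(x)^2}$ and normalise. Write two independent samples as $A+B$ and $A-B$. By (G) and the Schur product theorem, the joint density of $(A,B)$ is a positive semidefinite kernel. Therefore
\[
\Cov\big(\cos(f,\phi),\phi(x)^2\big)=-4\,\E\big[A(x)\sin(f,A)\cdot B(x)\sin(f,B)\big]\le0.
\]
So $\E\cos(f,\phi)$ increases with $m$. Letting $m\to\infty$ removes $x$ from $\Lambda$. It follows that, for finitely supported $F$, the characteristic function $\hat\nu_\Lambda(F)=\nu_\Lambda(\cos(F,\nabla\phi))$ is decreasing in $\Lambda$. Together with \eqref{e:BL}, this gives a limit $\mu^+$ that does not depend on the exhaustion. It is a symmetric, shift-invariant gradient Gibbs measure with zero tilt and Gaussian tails.

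For a fixed cube $\Lambda$ and large $|x|$, monotonicity gives
\[
\hat\mu^+(F-\tau_xF)\le\hat\nu_{\Lambda\cup\tau_x\Lambda}(F-\tau_xF)=\hat\nu_\Lambda(F)^2.
\]
Average over $x$ and then let $\Lambda\uparrow\Z^d$. The ergodic average of $\e^{i(F,\eta)}$ has second absolute moment at most $\hat\mu^+(F)^2$, and so it is constant. Thus $\mu^+$ is ergodic.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:examples}]
If $w(s)=\sum_j\rho_j\e^{-k_js^2/2}$, then
\[
w(s+t)w(s-t)=\sum_{j,l}\rho_j\rho_l\,\e^{-(k_j+k_l)(s^2+t^2)/2}\cosh((k_j-k_l)st).
\]
For \eqref{e:cos}, the same kernel is a multiple of $\e^{-\beta\theta(s^2+t^2)}\exp(2\beta\int\cos ks\cos kt\,\pi(\d k))$. Both are positive semidefinite. It remains to prove (U) in part (b).

\medskip\noindent\textbf{Step 1: Equality of the energies.}
Let $\Lambda_n=[-n,n]^d\cap\Z^d$. The functions $|\Lambda_n|^{-1}\log Z_{\Lambda_n}$ of $\beta$ are convex, and they are locally bounded by comparison with Gaussian integrals. Along a subsequence they converge to a convex function $P$. Fix $\beta$ outside the countable set where $P$ is not differentiable.

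Let $\mu$ be a phase at this $\beta$, and let $\nabla\psi$ have law $\mu$. Let $\bar\psi$ be the average of $\psi$ over $\Lambda_n$. Since the tilt is zero, the mean ergodic theorem gives $\E\sum_{\Lambda_n}(\psi-\bar\psi)^2=o(n^{d+2})$. Cut off $\psi-\bar\psi$ in a boundary layer of width $\delta n$, and let $\delta\to0$ slowly. This gives extensions of the boundary data with $\E\|\nabla\tilde\psi\|^2=o(n^d)$. By \eqref{e:Z}, summed over $\kappa$, the functions $|\Lambda_n|^{-1}\E\log Z_{\Lambda_n}^\psi$ also converge to $P$, at every inverse temperature. By convexity the derivatives at $\beta$ converge. Hence $\sum_i\mu(V(\eta_i(0)))=\sum_i\mu^+(V(\eta_i(0)))$.

\medskip\noindent\textbf{Step 2: Equality of the measures.}
Write independent samples of $\nu_\Lambda^\psi$ and $\nu_\Lambda$ as $A+B$ and $A-B$. Then $A=B$ outside $\Lambda$, and the joint density is again a positive semidefinite kernel. Average over $\psi$ and let $\Lambda\uparrow\Z^d$. We find that, for $(\eta',\eta)$ with law $\mu\otimes\mu^+$, the form
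\[
\mathcal B(F,F')=\E\Big[F\Big(\frac{\eta'+\eta}2\Big)F'\Big(\frac{\eta'-\eta}2\Big)\Big]
\]
is symmetric and positive semidefinite on continuous local functions of at most linear growth. By \eqref{e:cos},
\[
\E\big[V(\eta'(b))-V(\eta(b))\big]=2\theta\,\mathcal B(\eta(b),\eta(b))+2\int\mathcal B(\sin k\eta(b),\sin k\eta(b))\,\pi(\d k).
\]
So Step 1 implies that $\mathcal B(\eta(b),\eta(b))=0$ for every bond $b$. By the Cauchy--Schwarz inequality,
\[
\E\big[(\eta'(b)+\eta(b))\e^{i(F,\eta'-\eta)}\big]=0
\]
for all finitely supported $F$. Since $\mu^+$ is even, this reads $\hat\mu^+\partial_{F(b)}\hat\mu=\hat\mu\,\partial_{F(b)}\hat\mu^+$. Hence, on any finite set of bonds, $\hat\mu=\hat\mu^+$ near the origin. As $\mu^+$ has Gaussian tails, $\mu=\mu^+$.
\end{proof}

\section{Homogenisation from local statistics}\label{s:hom}

\subsection{A local measure of the error}

Let $\mu$ be a phase. Sample $(\kappa,\eta_0)$ from $\tilde\mu$ and run the stationary Langevin dynamics $(\eta_t)$ for the potentials $V_{\kappa_b}$. Let $\sE_\mu$ denote the expectation. By \cite[Lemmas 6.1 and 7.3]{BCS}, the field
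\[
a(t,b)=V''_{\kappa_b}(\eta_t(b))\in[c_0,C_0]
\]
is stationary and ergodic under space-time shifts, and reversible in time. We view $a(t,x)$ as a diagonal matrix. We first recall the construction of correctors; see \cite{GOS} for this setting and \cite{JKO} for the general method.

\begin{lemma}\label{l:corrector}
For $e\in\R^d$ and $\delta>0$, let $\chi_\delta$ be the unique bounded solution of
\begin{equation}\label{e:corr}
\delta\chi_\delta-\partial_t\chi_\delta+\nabla^*a(e+\nabla\chi_\delta)=0.
\end{equation}
As $\delta\to0$, we have $\delta\sE_\mu\chi_\delta^2\to0$, and $\nabla\chi_\delta$ converges in $L^2$ to a stationary field $\Psi$. Moreover, $\sE_\mu[a(e+\Psi)]=q(\mu)e$.
\end{lemma}

\begin{proof}
The solution is stationary, so testing \eqref{e:corr} with $\chi_\delta$ gives
\begin{equation}\label{e:corrE}
\delta\sE_\mu\chi_\delta^2+\sE_\mu[\nabla\chi_\delta\cdot a(e+\nabla\chi_\delta)]=0.
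\end{equation}
Let $\Psi$ be a weak limit point of $\nabla\chi_\delta$. Let $T$ be the spectral projection of the group of space-time shifts onto spatial frequencies of size at least $\theta$ and temporal frequencies of size at most $1/\theta$. Then $T\chi_\delta$ is bounded in $L^2$. Its weak limit $\chi$ satisfies $\nabla\chi=T\Psi$ and $\partial_t\chi=\nabla^*Ta(e+\Psi)$. Testing with $\chi$ gives $\sE_\mu[T\Psi\cdot a(e+\Psi)]=0$.

As a weak limit of gradients, $\Psi$ has no spectral mass at spatial frequency zero. So $T\Psi\to\Psi$ as $\theta\to0$, and $\sE_\mu[\Psi\cdot a(e+\Psi)]=0$. The same argument, applied to the difference of two limit points, shows that $\Psi$ is unique. Comparison with \eqref{e:corrE} now yields
\[
\delta\sE_\mu\chi_\delta^2+\sE_\mu[(\nabla\chi_\delta-\Psi)\cdot a(\nabla\chi_\delta-\Psi)]\to0.
\]

Define a matrix by $\bar ae=\sE_\mu[a(e+\Psi)]$. Testing \eqref{e:corr} and its time-reversed version against each other shows that time reversal transposes $\bar a$. So $\bar a$ is symmetric. Also $e\cdot\bar ae=\sE_\mu[(e+\Psi)\cdot a(e+\Psi)]$, which is the usual formula for half the limiting covariance of the random walk with rates $a$ \cite{GOS}. This is how $q(\mu)$ is defined in \cite[Theorem 7.6]{BCS}.
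\end{proof}

Let $Q_\ell=[0,\ell^2]\times([-\ell,\ell]^d\cap\Z^d)$. Fix a non-zero smooth function $\zeta\ge0$ with compact support in $(0,1)\times(-1,1)^d$. Let $\langle\cdot\rangle_\ell$ be the average over $Q_\ell$ with weight proportional to $\zeta(t/\ell^2,x/\ell)$, and let $\|\cdot\|_\ell$ be the root mean square over $Q_\ell$. For any coefficients $a$ with values in $[c_0,C_0]$, define
\[
\cE_\ell(a)=\sup\Big\{\big|\langle(a-q)\nabla v\rangle_\ell\big|:\ \partial_tv+\nabla^*a\nabla v=0\text{ in the interior of }Q_\ell,\ \|\nabla v\|_\ell\le1\Big\}.
\]
This is bounded uniformly in $\ell$ and $a$. For a general $v$, we may subtract the solution with the same right-hand side and zero initial and boundary values. By Duhamel's formula this gives
\begin{equation}\label{e:coarse}
\big|\langle(a-q)\nabla v\rangle_\ell\big|\le\cE_\ell(a)\|\nabla v\|_\ell+C_\ell\|\partial_tv+\nabla^*a\nabla v\|_{L^1(Q_\ell)},
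\end{equation}
where the last norm is over interior sites. In particular $|\cE_\ell(a)-\cE_\ell(a')|\le C_\ell\|a-a'\|_\ell$.

\begin{lemma}\label{l:error}
If $\mu$ is a phase with stiffness $q\,\mathrm{Id}$, then $\sE_\mu[\cE_\ell(a)^2]\to0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Fix a coordinate vector $e$ and let $\chi=\chi_{\ell^{-2}}$. By Lemma \ref{l:corrector} and the ergodic theorem, every sequence $\ell\to\infty$ has a subsequence along which the following holds almost surely: $\ell^{-1}\|\chi\|_\ell\to0$, and the parabolic rescaling of $a(e+\nabla\chi)$ converges weakly in $L^2$ to $qe$. Fix such a realisation.

Let $v=v_\ell$ be admissible in the definition of $\cE_\ell$. The rescaled functions $\ell^{-1}v(\ell^2t,\ell x)$ have gradients bounded in $L^2$, and time derivatives bounded in $L^2H^{-1}$. After we subtract constants, they are bounded in $L^2$, and by the Aubin--Lions lemma they are precompact in $L^2_{\mathrm{loc}}$.

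Write $\zeta$ also for the weight of $\langle\cdot\rangle_\ell$, and $\int$ for integration in time and summation in space. Test the equation for $v$ with $\zeta\chi$, test \eqref{e:corr} with $\zeta v$, and subtract. The terms containing $\zeta\,\nabla\chi\cdot a\nabla v$ cancel, and we obtain
\[
\int\zeta\,e\cdot a\nabla v=-\int v\,\nabla\zeta\cdot a(e+\nabla\chi)+\int\chi\big(\nabla\zeta\cdot a\nabla v-v\,\partial_t\zeta-\ell^{-2}\zeta v\big).
\]
Here $v$ and $\chi$ are evaluated at $x+e_i$ when they multiply $\nabla_i\zeta(x)$. The last integral is $O(\ell^{-1}\|\chi\|_\ell)$. The first integral on the right pairs a precompact sequence with a weakly convergent one. So it equals $-\int v\,\nabla\zeta\cdot qe+o(1)=\int\zeta\,qe\cdot\nabla v+o(1)$.

Thus $\cE_\ell\to0$ almost surely along a subsequence of any given sequence. Since $\cE_\ell$ is bounded, the lemma follows.
\end{proof}

\subsection{Linear response}

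Fix an environment $\omega$ and independent two-sided Brownian motions $W(x)$. For a source $f$, consider
\[
\d\phi_t=(-\partial H_\omega(\phi_t)+f)\,\d t+\sqrt2\,\d W_t\qquad\text{in }\Lambda.
\]
If $r=0$, we also allow boundary data $\psi$. If $r_b>0$, then $H_\omega$ has a kink. In that case we replace $|\phi(x_b)|$ by $(\phi(x_b)^2+\theta^2)^{1/2}$. The second derivative of the boundary term is still at least $c_0$. We take $\theta=\theta(\omega,n)$ so small that the local limits and the moment generating functions below are unaffected in the limit.

By strong convexity, each of these equations has a unique stationary solution, which is a function of $W$. Its law at a fixed time is proportional to $\e^{(f,\phi)}\nu^\psi_\omega$. We write $\sE_\omega$ for the expectation over $W$. We reserve $\phi_t$ for the solution with $f=0$ and $\psi=0$, and we set $a=V_\kappa''(\nabla\phi_t)$.

Let $\phi'$ and $\phi''$ be two stationary solutions whose sources differ by $f$, and let $v=\phi'-\phi''$. Then
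\begin{equation}\label{e:lin}
\partial_tv+\nabla^*\hat a\nabla v=f,\qquad\hat a=\int_0^1V_\kappa''(\nabla\phi''+s\nabla v)\,\d s.
\end{equation}
On bonds with $r_b>0$ the coefficient is a different one, which is still at least $c_0$. We test \eqref{e:lin} with $v$, or with $v-\tilde\psi$, and use stationarity. This gives
\begin{align}
\sE_\omega\|\nabla v\|^2&\le c_0^{-2}\|F\|^2&&\text{if the boundary data agree and }f=\nabla^*F,\label{e:E1}\\
\sE_\omega\|\nabla v\|^2&\le C\|\nabla\tilde\psi\|^2&&\text{if }f=0\text{ and the boundary data differ by }\psi.\label{e:E2}
\end{align}
In the second case the maximum principle also gives $\min(0,\min\psi)\le v\le\max(0,\max\psi)$.

From now on we drop the index $n$, and $\E$ denotes the expectation over both $\omega$ and $W$.

\begin{lemma}\label{l:response}
Let $(\omega,g)$ be a $q$-homogeneous sequence. Let $\phi',\phi'',v$ and $f$ be as above, with $f$ deterministic. Assume that
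\begin{itemize}
\item[(i)] $\|p\|_\infty\,\E\big(\|\nabla(\phi'-\phi)\|^2+\|\nabla(\phi''-\phi)\|^2\big)\to0$,
\item[(ii)] $\E\|\nabla v\|^2=O(\|\nabla g\|^2)$ and $\|f\|=o(\|\nabla g\|)$.
\end{itemize}
Then $\E\big|q(\nabla g,\sE_\omega\nabla v)-(g,f)\big|=o(\|\nabla g\|^2)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: The local error is small.}
Seen from a $p$-random site, the joint laws of $\kappa$, $(\nabla\phi_t)_{t\ge0}$ and $W$ are tight, because the drifts have bounded second moments. The drifts are local and continuous. So every limit point solves the infinite volume Langevin system, started from a local limit, and it is stationary with bounded second moments. That system has a Lipschitz drift and satisfies pathwise uniqueness (see the proof of \cite[Lemma 6.1]{BCS}). Hence $\tau_xa$ converges in law, along subsequences, to a mixture of the stationary environments of phases with stiffness $q\,\mathrm{Id}$. Since $\cE_\ell$ is bounded and continuous, Lemma \ref{l:error} gives
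\begin{equation}\label{e:small1}
\lim_{\ell\to\infty}\limsup_{n\to\infty}\sum_xp(x)\,\E\big[\cE_\ell(\tau_xa)^2\big]=0.
\end{equation}
By (i), the local gradients of $\phi'-\phi$ and $\phi''-\phi$ at a $p$-random site tend to zero in probability. Each $V_\kappa''$ is bounded and continuous, and $(\kappa,\nabla\phi)$ is tight. So for fixed $\ell$
\begin{equation}\label{e:small2}
\sum_xp(x)\,\E\|\tau_x(\hat a-a)\|_\ell^2\to0.
\end{equation}

\medskip\noindent\textbf{Step 2: Replacing the flux.}
Let $J=\sE_\omega[(\hat a-q)\nabla v]$, which does not depend on time. Testing \eqref{e:lin} with $g$ gives
\[
(g,f)-q(\nabla g,\sE_\omega\nabla v)=(\nabla g,J).
\]
Let $J_\ell(x)=\langle\tau_xJ\rangle_\ell$. Moving the average onto $\nabla g$, we get
\[
\E|(\nabla g,J-J_\ell)|\le C\ell\|\nabla^2g\|\,(\E\|\nabla v\|^2)^{1/2}=o(\|\nabla g\|^2).
\]
Near the support of $g$ we have $\partial_tv+\nabla^*a\nabla v=f+\nabla^*((a-\hat a)\nabla v)$. So \eqref{e:coarse} implies
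\[
|J_\ell(x)|\le\sE_\omega\Big[\big(\cE_\ell(\tau_xa)+C_\ell\|\tau_x(\hat a-a)\|_\ell\big)\|\tau_x\nabla v\|_\ell\Big]+C_\ell\|\tau_xf\|_\ell.
\]
Multiply by $|\nabla g(x)|$, sum over $x$, and apply the Cauchy--Schwarz inequality. By (ii) and \eqref{e:small2},
\[
\E|(\nabla g,J_\ell)|\le C\|\nabla g\|^2\Big(\sum_xp(x)\,\E[\cE_\ell(\tau_xa)^2]\Big)^{1/2}+o(\|\nabla g\|^2),
\]
where $C$ does not depend on $\ell$. The claim follows from \eqref{e:small1}.
\end{proof}

For a test function $g$ we write
\[
X_g=q(\nabla g,\nabla\phi).
\]

\begin{proposition}\label{p:mgf}
If $(\omega,g)$ is $q$-homogeneous, then
\begin{equation}\label{e:mgf}
\E\Big|\log\nu_\omega(\e^{X_g})-\frac q2\|\nabla g\|^2\Big|=o(\|\nabla g\|^2).
\end{equation}
Suppose in addition that $r=0$, and that $\psi$ has extensions with $\|p\|_\infty\|\nabla\tilde\psi\|^2\to0$. Then \eqref{e:mgf} also holds with $\nu_\omega^\psi$ and $X_g-\nu_\omega^\psi(X_g)$ in place of $\nu_\omega$ and $X_g$.
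\end{proposition}

\begin{proof}
Let $0\le s\le1$. Let $\phi'$ have the source $f=sq\nabla^*\nabla g$, let $\phi''$ have no source, and give both the boundary data $\psi$ (which is zero for the first claim). Then
\[
\frac{\d}{\d s}\log\nu_\omega^\psi\big(\e^{s(X_g-\nu^\psi_\omega(X_g))}\big)=q(\nabla g,\sE_\omega\nabla v).
\]
We have $\|p\|_\infty\|\nabla g\|^2\le d\|\nabla g\|_\infty^2\to0$ and $\|f\|\le C\|\nabla^2g\|$. So \eqref{e:E1} and \eqref{e:E2} give the hypotheses of Lemma \ref{l:response}. The right-hand side above is therefore $sq\|\nabla g\|^2+o(\|\nabla g\|^2)$ in $L^1$. It is always at most $C\|\nabla g\|^2$ in absolute value, so we may integrate over $s$.
\end{proof}

\begin{corollary}\label{c:LD}
Assume (U). Let $(\omega,g)$ be regular, with natural laws $\P$ and $\|\nabla g\|\ge1$. Then for all $\delta,L>0$ and all large $n$,
\[
\P\Big(\Big|\log\nu_\omega(\e^{X_g})-\frac q2\|\nabla g\|^2\Big|>\delta\|\nabla g\|^2\Big)\le\e^{-L\|\nabla g\|^2}.
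\]
\end{corollary}

\begin{proof}
Suppose that this fails along a subsequence, and let $\Q$ be $\P$ conditioned on the event in question. Then $\mathcal H(\Q\mid\P)\|p\|_\infty\le Ld\|\nabla g\|_\infty^2\to0$. By Lemma \ref{l:local} the sequence is $q$-homogeneous under $\Q$. This contradicts \eqref{e:mgf}.
\end{proof}

\section{The Dirichlet free field}\label{s:gff}

For $u\in C_c^\infty(\R^d)$ let $g_\eps^u(x)=\eps^{d/2-1}u(\eps x)$, and let $X_\eps(u)=X_{g_\eps^u}$. Then
\[
\|\nabla g_\eps^u\|^2\to\int|\nabla u|^2,\qquad\|\nabla g^u_\eps\|_\infty=O(\eps^{d/2}),\qquad\|\nabla^2g^u_\eps\|=O(\eps).
\]
The next lemma shows that these observables determine the limit, including its boundary condition.

\begin{lemma}\label{l:boundary}
Let $\Lambda_\eps$ approximate $D$. Consider random fields that vanish outside $\Lambda_\eps$ and satisfy $\E(f,\phi)^2\le(f,G_{\Lambda_\eps}f)/c_0$ for all $f$. Suppose that $X_\eps(u)$ converges in law to $\mathcal N(0,q\int|\nabla u|^2)$ for all $u$ in a subset of $C_c^\infty(D)$ that is dense in $H_0^1(D)$. Then $\Phi_\eps(f)$ converges in law to $\mathcal N(0,(f,G_Df)/q)$ for all $f\in C_c^\infty(\R^d)$.
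\end{lemma}

\begin{proof}
Let $f_\eps(x)=\eps^{1+d/2}f(\eps x)$. We have
\[
(f_\eps,G_{\Lambda_\eps}f_\eps)=\sup\big\{2(f_\eps,g)-\|\nabla g\|^2:\ g=0\text{ outside }\Lambda_\eps\big\}\to(f,G_Df).
\]
The lower bound follows from (D1), by taking $g=g_\eps^u$. For the upper bound, the rescaled maximisers are bounded in $H^1$, and by (D2) their limit points lie in $H_0^1(D)$.

Let $u_f=G_Df/q$. The difference $\Phi_\eps(f)-X_\eps(u)$ equals $(f_\eps-q\nabla^*\nabla g^u_\eps,\phi)$. Its second moment is at most
\[
c_0^{-1}\Big((f_\eps,G_{\Lambda_\eps}f_\eps)-2q(f_\eps,g_\eps^u)+q^2\|\nabla g_\eps^u\|^2\Big)\to c_0^{-1}q^2\int|\nabla(u_f-u)|^2.
\]
We let $u\to u_f$ and note that $q\int|\nabla u_f|^2=(f,G_Df)/q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:gff}]
Let $\omega=(\Lambda_\eps,0,\kappa)$ have the natural law, and let $0\ne u\in C_c^\infty(D)$. The sequence $(\omega,g_\eps^u)$ is regular by (D1). It is $q$-homogeneous by Lemma \ref{l:local} or Lemma \ref{l:ginibre}. Proposition \ref{p:mgf}, applied to $tu$, shows that
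\[
\nu_\omega(\e^{tX_\eps(u)})\to\exp\Big(\frac{qt^2}2\int|\nabla u|^2\Big)
\]
in probability, for every $t\in\R$. The left-hand side is bounded by \eqref{e:BL}, so we can average over $\kappa$. Lemma \ref{l:boundary} now gives convergence in law, and \eqref{e:BL} upgrades this to convergence of exponential moments. The variance bound in \eqref{e:BL} also gives tightness in $H^{-s}$ for $s>d/2$.
\end{proof}

\section{Boundary clusters and SLE\texorpdfstring{$_4$}{4}}\label{s:sle}

In this section $d=2$. We use the following theorem of \v Sver\'ak \cite{Sve}. Let $B$ be a disc, and let $K_n\subset\overline B$ be connected compact sets that contain $\partial B$ and converge to $K$ in the Hausdorff metric. Then weak $H^1$ limits of functions in $H_0^1(B\setminus K_n)$ belong to $H_0^1(B\setminus K)$. In particular $\Lambda_\eps$ approximates $D$.

We fix a countable set $\cU\subset C_c^\infty(D)\setminus\{0\}$ such that, for every non-empty open $D'\subset D$, the elements of $\cU$ supported in $D'$ are dense in $H_0^1(D')$.

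\subsection{Non-zero boundary data}

\begin{lemma}\label{l:data}
In the setting of Theorem \ref{t:sle}(a), $\Phi_\eps$ converges in law to $\Phi$.
\end{lemma}

\begin{proof}
For constant data this is Theorem \ref{t:gff}. Consider two-arc data. The law $\Q$ of $\kappa$ under the extension of $\nu_{\Lambda_\eps}^\psi$ has density proportional to $Z_\omega^\psi/Z_\omega$ with respect to the natural law $\P$. Since $\partial D$ has zero area, the number of boundary bonds is $o(\eps^{-2})$. So the extension of $\psi$ by zero satisfies $\|\nabla\tilde\psi\|^2=o(\eps^{-2})$, and \eqref{e:Z} gives $\mathcal H(\Q\mid\P)=o(\eps^{-2})$.

For $u\in\cU$, the weights of $g_\eps^u$ satisfy $\|p\|_\infty=O(\eps^2)$. By Lemma \ref{l:local}, the sequence $(\omega,g_\eps^u)$ is $q$-homogeneous under $\Q$. The second part of Proposition \ref{p:mgf} and Lemma \ref{l:boundary} show that $\phi-\nu_\omega^\psi(\phi)$ scales to the zero-boundary GFF.

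It remains to find the limit of $\nu_\omega^\psi(\phi)$. First replace $\psi$ by $\psi'(\eps\,\cdot)$ with $\psi'$ smooth, keeping the law $\Q$. Apply Lemma \ref{l:response} with $f=0$ to the solutions with boundary data $\psi'$ and $0$. Its hypotheses hold by \eqref{e:E2}. The function $\bar v=\sE_\omega v=\nu_\omega^{\psi'}(\phi)$ has bounded Dirichlet energy, and $(\nabla g_\eps^u,\nabla\bar v)\to0$ in probability for every $u\in\cU$. By (D2), its limit points lie in $\psi'+H_0^1(D)$, and they are harmonic. So $\bar v$ converges in $L^2(D)$, in probability, to the harmonic extension of $\psi'$.

Finally, we can enclose $\psi$ between smooth data $\psi^-\le\psi^+$ with values in $[0,h]$, whose boundary values differ only near the endpoints of $L$. Their harmonic extensions are then arbitrarily close in $L^2(D)$. By the maximum principle, $\nu_\omega^{\psi^-}(\phi)\le\nu_\omega^\psi(\phi)\le\nu_\omega^{\psi^+}(\phi)$. This concludes the proof.
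\end{proof}

\subsection{Convergence of the cluster}

\begin{proof}[Proof of Theorem \ref{t:sle}(a)]
\textbf{Step 1: The Markov property.}
Open bonds join heights of the same sign, so $\phi\ge0$ on $\cA_\eps$. Let $\xi_\eps$ consist of $\cA_\eps$ and the heights on it. Let $\Lambda_\eps'$ be the set of sites of $\Lambda_\eps$ that do not belong to $\cA_\eps$. A bond from a site $y$ of $\cA_\eps$ to a site $x\in\Lambda'_\eps$ is closed. By \eqref{e:open}, its joint weight is
\begin{equation}\label{e:closed}
\min\big(w(\phi(y)-\phi(x)),\,w(\phi(y)+\phi(x))\big)=w(\phi(y)+|\phi(x)|).
\end{equation}
The bonds inside $\Lambda_\eps'$ are unconstrained. Hence, given $\xi_\eps$, the field on $\Lambda_\eps'$ has the law $\nu_{\Lambda_\eps',r}$ of \eqref{e:pinned}, with $r_b=\phi(y)$.

Write $\Phi_\eps=\fm_\eps+\Phi_\eps'$, where the two terms come from the sites in $\cA_\eps$ and in $\Lambda_\eps'$ respectively. Then $\fm_\eps$ is a non-negative measure. Since $\Phi_\eps'$ is centred, the maximum principle shows that the expected total mass of $\fm_\eps$ is at most $h\eps^2|\Lambda_\eps|$. The fields $\Phi_\eps'$ are tight by \eqref{e:BL}. Along a subsequence, $(\cA_\eps,\fm_\eps,\Phi_\eps')$ therefore converges in law to some $(A,\fm,\Phi')$. The set $A$ is connected, contains $\partial D$, and carries $\fm$. By Lemma \ref{l:data}, $\fm+\Phi'$ has the law of $\Phi$.

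\medskip\noindent\textbf{Step 2: Homogenisation away from the cluster.}
Fix $u\in\cU$ and $k\in\mathbb N$, and let $\mathcal G_\eps=\{\dist(\cA_\eps,\supp u)>1/k\}$. We claim that on $\mathcal G_\eps$, the L\'evy distance between $\mathcal N(0,q\int|\nabla u|^2)$ and the conditional law of $X_\eps(u)$ given $\xi_\eps$ tends to zero in probability.

It suffices to consider subsequences along which the probability of $\mathcal G_\eps$ is bounded below. Condition on $\mathcal G_\eps$ and sample $\kappa$ given $\phi$. By Step 1, the environment $\omega=(\Lambda_\eps',r,\kappa)$ has a natural law, and $(\omega,g_\eps^u)$ is regular. Under (U) it is $q$-homogeneous by Lemma \ref{l:local}.

Under (G), with constant data, consider the law of $(\kappa,\nabla\phi)$ near the support of $g_\eps^u$. It has bounded density with respect to the corresponding law under the extension of $\nu_{\Lambda_\eps}$. By Lemma \ref{l:ginibre}, every local limit is then absolutely continuous with respect to $\tilde\mu^+$. It is also shift-invariant, and $\tilde\mu^+$ is ergodic \cite[Lemma 3.10]{BCS}, so the two are equal.

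In both cases Proposition \ref{p:mgf} applies. We average over $\kappa$ as in the proof of Theorem \ref{t:gff}, and the claim follows.

\medskip\noindent\textbf{Step 3: Identification of the limit.}
By Skorokhod's theorem, we may couple the $\xi_\eps$ so that $(\cA_\eps,\fm_\eps)\to(A,\fm)$ almost surely. After a further diagonal extraction, the convergence in Step 2 holds almost surely for all $u\in\cU$ with $\supp u\cap A=\emptyset$. Fix such a realisation.

The bilinear interpolation of a function that vanishes outside $\eps\Lambda_\eps'$ is zero on the connected set $\cA_\eps\cup D_\eps^c$. By \v Sver\'ak's theorem, $\Lambda_\eps'$ approximates $D\setminus A$. Lemma \ref{l:boundary} now shows that the conditional law of $\Phi_\eps'$ given $\xi_\eps$ converges to that of the zero-boundary GFF with covariance $G_{D\setminus A}/q$. This is therefore the law of $\Phi'$ given $(A,\fm)$. By Theorem \ref{t:ALS}, $A$ is the first passage set of $\fm+\Phi'$. So all subsequential limits agree.
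\end{proof}

\subsection{Convergence of the interface}

Consider two-arc data, and let $\cC_\eps$ be the union of $L_\eps$ and the open paths that start from it. No open bond touches $R_\eps$, so $\cA_\eps=\cC_\eps\cup\partial D_\eps$. Part (a) does not yet exclude that $\cC_\eps$ runs along $R_\eps$ at a microscopic distance. We rule this out by a change of the boundary data, inspired by the Gaussian identities of Lupu and Werner \cite{LW}.

\begin{lemma}\label{l:notouch}
For every $z\in R$, we have $\lim_{\delta\to0}\limsup_{\eps\to0}\P(\dist(\cC_\eps,z)<\delta)=0$.
\end{lemma}

\begin{proof}
Let $0\le\vartheta\le1$ be smooth, equal to one on a disc $B(z,\rho)$, and with compact support disjoint from $L$. Put $\vartheta_\eps=\vartheta(\eps\,\cdot)$. Consider the boundary data $\psi_t=\psi-t\vartheta_\eps$ for $0\le t\le1$. Let
\[
\mathcal K=\min\big\{\|\nabla u\|^2:\ u=0\text{ on }\cC_\eps,\ u=\vartheta_\eps\text{ on }R_\eps\big\}.
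\]

\medskip\noindent\textbf{Step 1: An upper bound on $Z^{\psi_t}$.}
Since $\psi_t\le0$ on $R_\eps$, the cluster of $L_\eps$ contains no site of $R_\eps$, for any $t$. Decompose $Z_{\Lambda_\eps}^{\psi_t}$ according to this cluster and the heights on it. The weight of the bonds with both endpoints in the cluster does not depend on $t$. Let $Y_t$ be the integral of the remaining weights over the remaining heights. The bonds that leave the cluster have the weight \eqref{e:closed}. Thus $Z_{\Lambda_\eps}^{\psi_t}/Z_{\Lambda_\eps}^\psi=\E[Y_t/Y_0]$.

Expand $Y_t=\sum_\kappa Y_t[\kappa]$ by means of \eqref{e:decomp}. The Hamiltonian in $Y_t[\kappa]$ is an even function of the heights $u$ off the cluster, including those on $R_\eps$. It stays convex after we subtract $\frac{c_0}2\|\nabla u\|^2$, where $u$ is extended by zero to the cluster. Let $u_*$ be the minimiser in $\mathcal K$. Writing $u=u'-tu_*$, we have $\|\nabla u\|^2=\|\nabla u'\|^2+t^2\mathcal K$. By Pr\'ekopa's theorem, $t\mapsto\e^{c_0t^2\mathcal K/2}Y_t[\kappa]$ is log-concave on $\R$, and it is even. Hence
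\begin{equation}\label{e:up}
Z_{\Lambda_\eps}^{\psi_t}/Z_{\Lambda_\eps}^\psi\le\E\,\e^{-c_0t^2\mathcal K/2}.
\end{equation}

\medskip\noindent\textbf{Step 2: A lower bound on $Z^{\psi_t}$.}
Fix $\omega=(\Lambda_\eps,0,\kappa)$. Shifting $\phi$ by $t\vartheta_\eps$ and using Jensen's inequality, we get
\[
\log\big(Z_\omega^{\psi_t}/Z_\omega^\psi\big)\ge t\big(\nabla\vartheta_\eps,\nu_\omega^\psi(V_\kappa'(\nabla\phi))\big)-Ct^2.
\]
Let $v$ be the difference of the stationary solutions with data $\psi$ and $0$. By evenness, $\nu_\omega^\psi(V_\kappa'(\nabla\phi))=\sE_\omega[\hat a\nabla v]$. We have $0\le v\le h$, and $v=0$ on $R_\eps$. Take a smooth cutoff $\vartheta'$ that equals one near $\supp\vartheta$ and vanishes near $L$. Testing \eqref{e:lin} with $\vartheta'(\eps\,\cdot)^2v$ shows that the expected Dirichlet energy of $v$ on the support of $\nabla\vartheta_\eps$ is at most $C$. Therefore $Z_\omega^{\psi_t}\ge\e^{-Ct}Z_\omega^\psi$, uniformly in $\kappa$ and $\eps$.

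\medskip\noindent\textbf{Step 3: Conclusion.}
Sum the last bound over $\kappa$ and compare with \eqref{e:up}. This gives $\P(\mathcal K\ge t^{-2})\le Ct$. Suppose that $\dist(\cC_\eps,z)<\delta$ and that $\eps$ is small. Then each circle around $z$ with radius in $(2\delta,\rho/2)$ contains an arc in $\overline{D_\eps}$ that joins $\cC_\eps$ to $R_\eps$. The interpolation of $u_*$ changes by one along this arc. Integrating over the radius gives $\mathcal K\ge c\log(\rho/\delta)-C$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sle}(b)]
The value $h=\sqrt{\pi/(2q)}$ is the height gap of the GFF with covariance $G_D/q$. By \cite{SS2}, $\Phi$ can be coupled with a chordal SLE$_4$ curve $\gamma$ as follows. The curve is simple and meets $\partial D$ only at the endpoints of $L$. Given $\gamma$, the field is the sum of independent GFFs on the two sides, with boundary value $h$ on the side of $L$, and $0$ on the side $O$ of $R$. The union of $\partial D$, $\gamma$ and the first passage set of the former field has the property in Theorem \ref{t:ALS}. So it equals $\A$, and $O$ is a component of $D\setminus\A$.

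Fix $z\in R$. By part (a), Lemma \ref{l:notouch} and Skorokhod's theorem, we may assume along a subsequence that, almost surely, $\cA_\eps\to\A$ and $\liminf\dist(\cC_\eps,z)>0$. A compact subset of $O$ lies in a connected compact subset of $O$ that comes arbitrarily close to $z$. For small $\eps$ the latter set avoids $\cA_\eps$. It can also be joined to $R_\eps$ inside a disc around $z$ that does not meet $\cC_\eps$. So it lies in $O_\eps$.

Every point of $\partial O\subset\A$ is then a limit of points of $O_\eps$, and also a limit of points of $\cA_\eps$. Hence it is a limit of points of $\partial O_\eps$.
\end{proof}

\section{Point values and the maximum}\label{s:max}

Let $d=2$ and $N=1/\eps$, and let $\omega=(\Lambda_\eps,0,\kappa)$ have the natural law. Write $d_x=\dist(x,\Lambda_\eps^c)$. Since $\Lambda_\eps^c$ is connected, we have the standard bound $G_{\Lambda_\eps}(x,x)\le\frac1{2\pi}\log d_x+C$; see \cite{KL}. For $2\le\rho\le\rho'/2$ and $\rho'\le d_x/2$, let
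\[
g_{x,\rho,\rho'}(y)=\sg\log\frac{\rho'}{(|y-x|\vee\rho)\wedge\rho'},\qquad X_{x,\rho,\rho'}=X_{g_{x,\rho,\rho'}}.
\]
Thus $X_{x,\rho,\rho'}$ is essentially the difference of two circle averages of $\phi$. For $g=g_{x,\rho,\rho'}$, a direct computation gives
\begin{equation}\label{e:log}
q\|\nabla g\|^2=\sg\log(\rho'/\rho)+O(1),\qquad\|\nabla g\|_\infty\le C/\rho,\qquad\|\nabla^2g\|\le C.
\end{equation}
Moreover, $\phi(x)-X_{x,\rho,\rho'}=(f,\phi)$, where
\begin{equation}\label{e:rest}
(f,G_{\Lambda_\eps}f)=G_{\Lambda_\eps}(x,x)-2qg(x)+q^2\|\nabla g\|^2\le\frac1{2\pi}\log\frac{d_x\rho}{\rho'}+C.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:max}]
\textbf{Step 1: Part (a).}
Take $x=x_\eps$, $\rho=N^\delta$ and $\rho'=d_x/2$. By \eqref{e:log}, the test functions $g_{x,\rho,\rho'}/\sqrt{\log N}$ give a regular sequence. It is $q$-homogeneous by Lemma \ref{l:local} or Lemma \ref{l:ginibre}. By Proposition \ref{p:mgf}, $X_{x,\rho,\rho'}/\sqrt{\log N}$ converges in law to $\mathcal N(0,(1-\delta)\sg)$. By \eqref{e:rest} and \eqref{e:BL}, the remainder has variance at most $C\delta\log N$. We let $\delta\to0$.

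\medskip
From now on we assume (U). Each test function $g$ used below is a linear combination, with fixed coefficients, of a bounded number of the functions $g_{x,\rho,\rho'}$. The radii are at least a fixed power of $N$, and $\|\nabla g\|^2\asymp\log N$. So Corollary \ref{c:LD} applies to every sequence of such functions. There are only polynomially many choices for the centres. Taking $L$ large, we see that with probability tending to one, $\kappa$ is such that
\begin{equation}\label{e:good}
\nu_\omega(\e^{X_g})=N^{o(1)}\exp\Big(\frac q2\|\nabla g\|^2\Big)
\end{equation}
uniformly over the centres. By a diagonal argument, we may assume this for all coefficients in any given countable set. We fix such a $\kappa$ and work under $\nu_\omega$.

\medskip\noindent\textbf{Step 2: The upper bound.}
Let $X_x=X_{x,N^\delta,d_x/2}$ if $d_x\ge N^{2\delta}$, and $X_x=0$ otherwise. By \eqref{e:rest}, \eqref{e:BL} and a union bound, $\max_x|\phi(x)-X_x|\le C\sqrt\delta\log N$ with probability tending to one. By \eqref{e:good} and \eqref{e:log}, $\nu_\omega(\e^{tX_x})\le N^{\sg t^2/2+o(1)}$. For $t=2/\sqrt\sg$ this gives
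\[
\nu_\omega\big(X_x\ge(2\sqrt\sg+\delta)\log N\big)\le N^{-2-t\delta+o(1)}.
\]
A union bound and the limit $\delta\to0$ give the upper bound.

\medskip\noindent\textbf{Step 3: High points have probability $N^{-o(1)}$.}
We use the multiscale second moment method of \cite{BDG}. Fix $0<\gamma<2$ and an integer $J\ge3$, and let $\rho_j=N^{1-j/J}$. Let $S$ be the set of sites $x$ such that $\eps x$ lies in a fixed closed disc in $D$. For $x\in S$ and $1\le j\le J-2$, set
\[
Y_{x,j}=X_{x,\rho_{j+1},\rho_j},\qquad E_x=\Big\{Y_{x,j}\ge\frac{\gamma\sqrt\sg}J\log N\text{ for all }j\Big\}.
\]
The gradients of the corresponding test functions have pairwise inner products $O(1)$. So by \eqref{e:good}, the $Y_{x,j}$ have the joint moment generating function of independent centred Gaussians with variance $\sg J^{-1}\log N$, up to a factor $N^{o(1)}$. The G\"artner--Ellis theorem gives
\[
\nu_\omega(E_x)=N^{-(J-2)\gamma^2/(2J)+o(1)},
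\]
uniformly in $x$.

For $x,y\in S$, let $i$ be the number of indices $j\in\{1,\dots,J-2\}$ with $|x-y|\le4\rho_j$. For $j>i$, the test function of $Y_{y,j}$ is supported in the disc of radius $\rho_j$ around $y$, and its gradient has $\ell^1$ norm $O(\rho_j)$. On that disc, the test functions centred at $x$ have gradients $O(1/\rho_j)$. So all these inner products are $O(1)$ as well. We apply \eqref{e:good} and Markov's inequality to the sum of all the $Y_{x,j}$ and of the $Y_{y,j}$ with $j>i$. This gives
\[
\nu_\omega(E_x\cap E_y)\le\nu_\omega(E_x)\,\nu_\omega(E_y)\,N^{i\gamma^2/(2J)+o(1)}.
\]
The proportion of pairs with a given $i$ is at most $CN^{-2i/J}$. Since $\gamma^2/2<2$, the second moment method yields $\nu_\omega(\bigcup_{x\in S}E_x)\ge N^{-o(1)}$.

\medskip\noindent\textbf{Step 4: Concentration.}
Let $M=\max_{x\in S}X_{x,\rho_{J-1},\rho_1}$. On $\bigcup_xE_x$ we have $M\ge\gamma\sqrt\sg(1-2/J)\log N$. By \eqref{e:log}, $M$ is Lipschitz with constant $C\sqrt{\log N}$ for the norm $\|\nabla\,\cdot\,\|$. So \eqref{e:conc} gives, for every $\delta>0$,
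\[
\nu_\omega\big(|M-\nu_\omega(M)|\ge\delta\log N\big)\le2N^{-c\delta^2}.
\]
Comparison with Step 3 shows that $\nu_\omega(M)\ge(\gamma\sqrt\sg(1-2/J)-\delta)\log N$ for large $N$. Hence $M\ge(\gamma\sqrt\sg(1-2/J)-2\delta)\log N$ with probability tending to one. By \eqref{e:rest}, \eqref{e:BL} and a union bound, we also have
\[
\max_{x\in S}|\phi(x)-X_{x,\rho_{J-1},\rho_1}|\le CJ^{-1/2}\log N
\]
with probability tending to one. Letting $\delta\to0$, $\gamma\to2$ and $J\to\infty$ completes the proof.
\end{proof}

\end{document}
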